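\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\grad}{\mathrm{grad\,}}
\renewcommand{\div}{\mathrm{div\,}}
\renewcommand{\vec}{\mathbf}
\newcommand{\eps}{\epsilon}
\newcommand{\Oe}{\mathcal O(\epsilon_0)}
\newcommand{\rmax}{\rho_{\max}}
\newcommand{\hmax}{h_{\max}}

\begin{document}

\begin{center} \Large
Implosion without self-similarity for the Euler equations with a general equation of state
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In multiple spatial dimensions a compressible fluid can implode: its density becomes unbounded in finite time. The known examples are exactly or asymptotically self-similar and rely on a scale invariant pressure law. It is shown that no such structure is needed. For every genuinely nonlinear barotropic fluid, Newtonian or relativistic, and in every dimension $d \geq 2$, there are Lipschitz continuous initial data whose solution implodes without forming a shock before. The density at the center can be prescribed as any increasing function of time that obeys an upper bound on its growth. In particular, the blow-up can be arbitrarily slow, and the velocity can remain arbitrarily small. The flows resemble exact solutions of linear acoustics with logarithmic singularities. As a consequence, arbitrarily small continuous data of bounded variation are obtained for which no bounded admissible weak solution exists on any time interval.
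\end{abstract}

\section{Introduction}

In one spatial dimension, the Riemann invariants of a barotropic fluid are transported along characteristics. A classical solution can therefore develop a shock, but its density stays bounded. In multiple spatial dimensions waves can also focus, and the density or the pressure can become unbounded at a point. Such a singularity is called an \emph{implosion}.

The first example was the converging shock of \cite{guderley42}, whose radial stability is studied in \cite{cialdea26}. Implosions that are continuous up to the collapse have been constructed in \cite{jenssen20,jenssen25}, and smooth ones in \cite{mrrs22,bcg25}. They have been extended to non-radial data in \cite{cgss23}, to non-isentropic flows in \cite{csv26} and to relativistic fluids in \cite{swz24}. Their instability is the subject of \cite{crs26}.

All these solutions are self-similar, or converge to a self-similar solution at the singularity (see also the discussion in \cite{ccsv26}). This requires a pressure law that is scale invariant, at least at high densities, and it forces the blow-up to follow a power law. A general material has no such symmetry; compare \cite{boyd17} for the restrictions that self-similarity places on the equation of state. The natural question therefore is whether implosion is a property of the Euler equations, or only of special pressure laws and special rates.

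This paper answers the question for Lipschitz continuous data. Every genuinely nonlinear barotropic fluid admits implosions, with no assumption on the asymptotic behaviour of the pressure. Moreover, the value at the center is a free function of time, subject only to monotonicity and to a bound on its growth. Thus there is no minimal blow-up rate, not even for a polytropic gas. In the self-similar isentropic examples the velocity diverges together with the density, whereas here it can be kept as small as desired. The data are not claimed to be smooth, and the question remains open for $C^\infty$ data. Lipschitz solutions are, however, unique among bounded admissible weak solutions (\cite{dafermos79}).

A point of comparison is the exact solution of linear acoustics in \cite{bk22}. There it is expressed by spherical means, it is used that evolution commutes with averaging, and it is shown that bounded data can produce a logarithmic singularity. A logarithm changes only by a constant under rescaling. Such a solution is thus close to a constant state on every single scale, while the constant drifts from one scale to the next. This suggests that a nonlinear flow can be led through the entire range of densities while it stays in the acoustic regime on each scale. Moreover, a radial acoustic wave is a mean of its own values at the center. This property survives in the nonlinear equations as a maximum principle, if the radius is taken as the evolution variable.

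Several further ideas are borrowed. Exchanging the roles of space and time is standard in control theory (\cite{li10}). Maximum principles for the equation of spherical means appear in \cite{weinstein57}. The Riccati equation for derivatives goes back to \cite{lax64}, and sign conditions on derivatives of radial flows are propagated in time in \cite{cai23}. Logarithmic data have been used to show ill-posedness of quasilinear wave equations in \cite{lindblad98}. The closest earlier results are those of \cite{jenssen20,jenssen25}, which contain continuous self-similar implosions of a polytropic gas with similarity exponent near 1.

The result has a consequence for weak solutions. It is known from \cite{brenner66,rauch86} that the linear estimates in $L^\infty$ and in $BV$ of the one-dimensional theory fail in multiple dimensions. Here it is shown that for arbitrarily small data a bounded admissible solution need not exist at all, even locally in time.

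The equations are introduced in Section \ref{sec:equations}, and the acoustic solution is discussed in Section \ref{sec:acoustic}. Section \ref{sec:implosion} states the main result, describes the construction and gives examples. Weak solutions are treated in Section \ref{sec:weak}. The relative energy estimate is reviewed in Appendix \ref{app:energy}, and the estimates on which the construction rests are proven in Appendix \ref{app:estimates}.

\section{Barotropic Euler equations} \label{sec:equations}

\subsection{Newtonian fluids}

Consider, in $d \geq 2$ spatial dimensions, the equations
\begin{align}
 \del_t \rho + \div(\rho \vec v) &= 0 & \del_t(\rho \vec v) + \div(\rho \vec v \otimes \vec v) + \grad p(\rho) &= 0 \label{eq:euler}
\end{align}
The pressure $p$ is a smooth function on $(0, \rmax)$, where $0 < \rmax \leq \infty$, with $c^2 := p'(\rho) > 0$. A state of rest $(\bar\rho, 0)$ is fixed throughout. The only structural assumption is \emph{genuine nonlinearity} above this state:
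\begin{align}
 \frac{\dd}{\dd \rho}(\rho c) > 0 \qquad \text{for } \bar\rho \leq \rho < \rmax \label{eq:gnl}
\end{align}
This is the usual convexity of $p$ as a function of the specific volume.

Instead of $\rho$, the variable $h := \int c\, \dd\rho/\rho$ shall be used, and $c$ is regarded as a function of $h$. The values of $h$ at $\bar\rho$ and $\rmax$ are denoted by $\bar h$ and $\hmax \leq \infty$. For a radial flow write $r := |\vec x|$, $\vec v = u \vec x/r$, $n := d-1$ and
\begin{align*}
 w &:= h + u & z &:= h - u
\end{align*}
Then \eqref{eq:euler} becomes
\begin{align*}
 \del_t w + (u+c)\del_r w &= -\frac{n c u}{r} & \del_t z + (u-c) \del_r z &= -\frac{n c u}{r}
\end{align*}
For $|u| < c$ these equations can be solved for the radial derivatives. With $D_\pm := \del_r \pm \alpha_\pm \del_t$ one obtains
\begin{align}
 D_+ w &= -\frac{n k_+}{2r}(w-z) & D_- z &= \frac{n k_-}{2r}(w-z) \label{eq:sideways}
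\end{align}
where $\alpha_\pm = 1/(c \pm u)$ and $k_\pm = c/(c \pm u)$.

\subsection{Relativistic fluids}

For a relativistic barotropic fluid, $\rho$ denotes the energy density and the speed of light is 1. Assume $\rho + p > 0$ and $0 < c \leq 1$. Write the radial velocity as $\tanh u$, and set $h := \int c \,\dd\rho/(\rho + p)$. With $X := \cosh u\, \del_t + \sinh u\, \del_r$ and $Y := \sinh u\, \del_t + \cosh u\, \del_r$ the equations of motion are
\begin{align*}
 Xh + c\, Yu &= -\frac{nc}{r} \sinh u & Xu + c\, Yh &= 0
\end{align*}
Their sum and their difference again have the form \eqref{eq:sideways}, now with
\begin{align*}
 \alpha_\pm &= \frac{1 \pm c \tanh u}{c \pm \tanh u} & k_\pm &= \frac{c}{c \pm \tanh u} \, \frac{\tanh u}{u}
\end{align*}
Genuine nonlinearity here means $1 - c^2 + c'(h) > 0$ for $\bar h \leq h < \hmax$.

\subsection{Common structure}

Both systems are invariant under $(t,u) \mapsto (-t,-u)$ and under $(t, \vec x) \mapsto (Lt, L\vec x)$, $L>0$. In both cases $\alpha_\pm$ and $k_\pm$ are smooth functions of $(w,z)$ near the diagonal, and
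\begin{align*}
 \alpha_\pm(h,h) &= \frac{1}{c(h)} & k_\pm(h,h) &= 1
\end{align*}
Define $g := -\del_w \alpha_+$ and $g_0(h) := g(h,h)$. One finds $2c^2 g_0 = 1 + c'(h)$ in the Newtonian case and $2c^2 g_0 = 1 - c^2 + c'(h)$ in the relativistic case. Genuine nonlinearity thus is the condition
\begin{align}
 g_0(h) > 0 \qquad \text{for } \bar h \leq h < \hmax \label{eq:g}
\end{align}
The construction uses only these properties, and the two cases are treated together.

\section{Exact acoustic solution} \label{sec:acoustic}

\subsection{Solution formulae}

Linearization around a state of rest with $c = 1$ yields
\begin{align}
 \del_t h + \div \vec v &= 0 & \del_t \vec v + \grad h &= 0 \label{eq:acoustic}
\end{align}
For $d = 3$ and data $(h_0, \vec v_0)$, Corollary 3.1 of \cite{bk22} gives
\begin{align}
 h(t, \vec x) = \left[ \del_r \big( r \langle h_0(\vec x + r \vec y) \rangle \big) - \frac1r \del_r \big( r^2 \langle \vec y \cdot \vec v_0(\vec x + r \vec y) \rangle \big) \right]_{r = t} \label{eq:bk}
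\end{align}
where $\langle \cdot \rangle$ is the mean over all unit vectors $\vec y$. For radial data, the value $H(t) := h(t,0)$ at the center thus involves a derivative of the data. Conversely, the solution is obtained from $H$ by an average, in any dimension.

\begin{lemma}[Mean of the central value] \label{lem:mean}
 For any smooth function $H$, the formulae
 \begin{align*}
  w(t,r) &= \big\langle (1 - y_1) H(t + r y_1) \big\rangle & z(t,r) &= \big\langle (1 + y_1) H(t + r y_1) \big\rangle
 \end{align*}
 define a radial solution of \eqref{eq:acoustic} with $h(t,0) = H(t)$.
\end{lemma}
\begin{proof}
 For every unit vector $\vec y$, the plane wave $(h, \vec v) = (1, -\vec y) H(t + \vec x \cdot \vec y)$ solves \eqref{eq:acoustic}. By linearity so does its mean over $\vec y$.
\end{proof}

Both formulae are averages with respect to probability measures. The differential form of this statement is \eqref{eq:sideways} with $\alpha_\pm = k_\pm = 1$: as $r$ increases, $w$ and $z$ are transported and relax towards each other. In this form it holds for the nonlinear equations as well.

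\subsection{Example of a logarithmic singularity} \label{ssec:log}

Take $H(t) = -\ln|t|$, and understand the solution in the sense of distributions. For $d \geq 2$ the means in Lemma \ref{lem:mean} are finite away from the origin. For $t \geq 0$ one finds
\begin{align*}
 h &= -\ln \frac{t + \sqrt{t^2 - r^2}}{2} \quad (r \leq t) & \text{for } d &= 2\\
 h &= 1 - \frac{(t+r)\ln(t+r) - (t-r)\ln|t-r|}{2r} & \text{for } d &= 3
\end{align*}
Up to the term $-\ln(r/2)$ and a sign, the first expression is the function $\mathscr L(r/t)$ that describes the singularity of the Riemann problem in \cite{bk22}. In every dimension $d \geq 2$, the functions $h + \ln(t+r)$ and $u$ are continuous and homogeneous of degree zero. Therefore
\begin{align}
 |h(t,r) - H(t+r)| + |u(t,r)| \leq \text{const} \label{eq:logbound}
\end{align}
If time runs backwards from $t = 1$, locally bounded data produce an unbounded $h$ at a bounded velocity.

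This solution is not Lipschitz continuous at $r = t$. For $d=3$ this cannot be avoided, because by \eqref{eq:bk} Lipschitz data yield a bounded $h$. The nonlinear equations behave differently. If $H$ decreases, the outgoing wave is a rarefaction, and genuine nonlinearity bounds its slope. It shall be shown that \eqref{eq:logbound} and the Lipschitz property can then be had together.

\section{Implosion} \label{sec:implosion}

\subsection{Main result}

Set $\Lambda(h) := 8/(c(h) g_0(h))$. The size of the acoustic regime around a state $h$ is measured as follows. Choose a continuous function $M > 0$ on $[\bar h, \hmax)$ such that $\alpha_\pm$ and $k_\pm$ are defined and smooth on the square
\begin{align*}
 Q(h) := \{ (w,z) : |w - h| \leq 1/M(h), \ |z - h| \leq 1/M(h) \}
\end{align*}
and such that
\begin{align}
 c(h) |\nabla \alpha_\pm| &\leq M(h), \qquad |\nabla k_\pm| \leq M(h), \qquad g \geq \tfrac12 g_0(h) \qquad \text{on } Q(h) \label{eq:M1}\\
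 |c'(h)| &\leq M(h) c(h), \qquad |\Lambda'(h)| \leq M(h) \Lambda(h) \label{eq:M2}
\end{align}
Any function that is locally large enough will do. Below, $\eps_0 \in (0,\frac12)$ is a small constant that depends only on $d$.

\begin{definition}[Slow history] \label{def:slow}
 A \emph{rate} is a smooth function $\delta > 0$ on $[\bar h, \hmax)$ with $\delta M \leq \eps_0$ and $|\delta'| \leq \eps_0$. A \emph{slow history} for $\delta$ is a smooth function $H : (0,\infty) \to [\bar h, \hmax)$ with $H = \bar h$ on $[1,\infty)$ and
 \begin{align}
  0 \leq -s H'(s) \leq \delta(H(s)) \qquad \text{for all } s > 0 \label{eq:slow}
 \end{align}
\end{definition}

Rates exist below any given positive continuous function. One can take $\delta(h) = \int_h^{\hmax} \mu$ with a smooth $\mu > 0$ that is sufficiently small.

The role of $t + r$ in \eqref{eq:logbound} is taken by the \emph{local time scale} $\tau(s,r)$, defined by
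\begin{align}
 \tau = s + \frac{r}{c_0(\tau)} \qquad \text{with} \quad c_0(\tau) := c(H(\tau)) \label{eq:tau}
\end{align}
By \eqref{eq:M2} and \eqref{eq:slow} one has $|\tau c_0'| \leq \eps_0 c_0$. Thus $(\tau - s) c_0(\tau)$ increases from $0$ to $\infty$ for $\tau > s$, with positive derivative. This shows that $\tau$ is well defined and smooth for $s, r \geq 0$, $(s,r) \neq (0,0)$.

\begin{theorem}[Prescribed central value] \label{thm:main}
 For every $d \geq 2$ there are constants $\eps_0, K > 0$ with $K \eps_0 \leq \frac12$ and the following property. Consider a Newtonian or relativistic fluid that satisfies \eqref{eq:g}, a rate $\delta$ and a slow history $H$. Then there is a radial solution of the Euler equations on $[0,1) \times \mathbb R^d$ such that
 \begin{enumerate}[i)]
  \item it is Lipschitz continuous on $[0,t_1] \times \mathbb R^d$ for every $t_1 < 1$, and equals the state of rest outside a fixed ball,
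  \item its central value is $h(t,0) = H(1-t)$,
  \item with $\tau = \tau(1-t, r)$ one has everywhere
  \begin{align}
   |h(t,r) - H(\tau)| + |u(t,r)| \leq K \delta(H(\tau)) \label{eq:mainbound}
  \end{align}
 \end{enumerate}
\end{theorem}

The proof is given in Section \ref{ssec:construction}.

\begin{corollary}[Implosion at an arbitrarily slow rate] \label{cor:implosion}
 Assume \eqref{eq:g}. Let $\eps > 0$, and let $\Omega : [0,1) \to (\bar\rho, \rmax)$ be nondecreasing with $\Omega(t) \to \rmax$ as $t \to 1$. Then there is a solution with property i) of Theorem \ref{thm:main} such that
 \begin{align*}
  \lim_{t \to 1} \rho(t,0) = \rmax
 \end{align*}
 and, for all $t$ and $\vec x$,
 \begin{align*}
  |\rho(0, \vec x) - \bar\rho| &\leq \eps & |\vec v(t, \vec x)| &\leq \eps & \rho(t, \vec x) &\leq \Omega(t)
 \end{align*}
\end{corollary}
\begin{proof}
 Choose a rate with $K\delta \leq \eps$. Take $\delta(\bar h)$ so small that all densities with $|h - \bar h| \leq K\delta(\bar h)$ are below $\Omega(0)$ and within $\eps$ of $\bar\rho$. At $t = 0$ one has $\tau \geq 1$ and $H(\tau) = \bar h$, so \eqref{eq:mainbound} yields the first two bounds.

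 The function $f(h) := h + K\delta(h)$ is increasing, and $f < \hmax$ because $K\delta < 1/M$. As $\tau \geq 1-t$, Equation \eqref{eq:mainbound} gives $h(t, r) \leq f(H(1-t))$. Choose levels $\bar h = h_1 < h_2 < \ldots \to \hmax$. As $s = 1-t$ decreases, let $H(s)$ rest at $h_j$ until $s \leq 1/j$ and until $\Omega(t)$ exceeds the density that belongs to $f(h_{j+1})$. Then let $H$ climb smoothly to $h_{j+1}$, subject to \eqref{eq:slow}. Each climb takes a finite interval of $\ln s$. This defines a slow history with the required properties.
\end{proof}

{\sl Note}: By rescaling $(t, \vec x)$ the time of implosion can be given any value. If it is made large, the perturbation of the state of rest is small in $W^{1,\infty}$. If it is made small, the perturbation is small in $L^\infty \cap BV$. The solutions also solve the full Euler equations, with $p(\rho)$ the pressure along an isentrope.

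\subsection{Procedure}

The solution is constructed with time reversed. In Sections \ref{ssec:estimates} and \ref{ssec:construction} and in Appendix \ref{app:estimates}, the singularity is therefore located at $t = 0$, the central value is $H(t)$, and $\tau = \tau(t,r)$.

Equations \eqref{eq:sideways} are solved in the direction of increasing $r$ on the half-line $t \geq 0$. In this evolution the characteristics of $w$ enter through $t = 0$, and those of $z$ leave there. One boundary condition is thus needed, and $\del_t w = 0$ is chosen. The singular coefficient $1/r$ is avoided by starting from a small radius $r_0 > 0$. This leads to the problem
\begin{align}
 \eqref{eq:sideways} \text{ for } t \geq 0, \ r \geq r_0 \qquad\quad w(t,r_0) = z(t,r_0) = H(t) \qquad\quad \del_t w(0,r) = 0 \label{eq:wall}
\end{align}
It is first solved for histories that are constant near $t = 0$. The estimates depend neither on $r_0$ nor on this truncation, and both are removed in a limit.

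\subsection{Notation and estimates} \label{ssec:estimates}

In estimates at a point $(t,r)$, the symbols $H$, $c_0$, $\delta$, $\Lambda$, $M$ without argument stand for $H(\tau)$, $c_0(\tau)$, $\delta(H(\tau))$, $\Lambda(H(\tau))$, $M(H(\tau))$. Further notation is
\begin{align*}
 R(\tau) &:= \tau c_0(\tau) & y &:= \frac{r}{R} = 1 - \frac{t}{\tau} \in [0,1] & P &:= -\del_t w & N &:= -\del_t z
\end{align*}
The function $R$ is increasing. Define
\begin{align*}
 b_-(y) &:= 3y + 25n(1 - \ee^{-2y}) & b_+(y) &:= b_-(y) + 100\, y\, \ee^{-2y}
\end{align*}
and the constants $K_1 := 103 + 50n$ and $K_2 := 8 + 4nK_1(8 + 12n)$. Then
\begin{align*}
 3y \leq b_- \leq b_+ \leq K_1 y
\end{align*}

\begin{theorem}[Estimates] \label{thm:estimates}
 Let $\eps_0$ be sufficiently small, depending only on $d$. Let $H$ be a slow history that is constant on $(0,t_0]$ for some $t_0 > 0$, and let $0 < 2r_0 \leq R(t_0)$. Then \eqref{eq:wall} has a smooth solution for all $r \geq r_0$, and
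 \begin{align}
  |w - H| \leq \delta\, b_+(y) \qquad\qquad |z - H| &\leq \delta\, b_-(y) \label{eq:A}\\
  0 \leq N &\leq K_2 \delta/\tau \label{eq:B}\\
  0 \leq P &\leq \Lambda/\tau \label{eq:C}
 \end{align}
\end{theorem}

This Theorem is proven in Appendix \ref{app:estimates}. Estimate \eqref{eq:A} is the nonlinear counterpart of \eqref{eq:logbound}. Only \eqref{eq:C} uses genuine nonlinearity. The slope of the outgoing wave is not claimed to be small, and the other two estimates need only its sign.

\subsection{Construction of the solution} \label{ssec:construction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Set $K := 2K_1$, and take $\eps_0 \leq 1/(2K)$ as in Theorem \ref{thm:estimates}.

 \emph{Limit.} Choose smooth functions $\chi_j(t) \geq t$ with $0 \leq \chi_j' \leq 1$ that are constant near $t = 0$ and equal to $t$ for $t \geq 1/j$. As $t \chi_j' \leq \chi_j$, the functions $H \circ \chi_j$ are slow histories for the same rate. Apply Theorem \ref{thm:estimates} to them with radii $r_0 = r_j \to 0$. Extend the solutions $(w_j, z_j)$ to $r \leq r_j$ independently of $r$.

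 Fix $t_1 > 0$. For $t \geq t_1 \geq 1/j$, the local time scales of $H \circ \chi_j$ and of $H$ agree, and $H(\tau)$ lies in the compact interval $[\bar h, H(t_1)]$. Estimate \eqref{eq:A} gives $|u_j|/r \leq K_1 \delta/R$. Estimates \eqref{eq:B}--\eqref{eq:C} bound the time derivatives, and \eqref{eq:sideways} then bounds the radial derivatives. Altogether
 \begin{align}
  |\nabla w_j| + |\nabla z_j| + \frac{|u_j|}{r} \leq \frac{C(t_1)}{\tau} \qquad \text{for } t \geq t_1 \label{eq:lipschitz}
 \end{align}
 with $\nabla = (\del_t, \del_r)$. A subsequence thus converges locally uniformly on $\{ t > 0, r \geq 0 \}$, and its derivatives converge weakly-$*$. The limit $(w,z)$ solves \eqref{eq:sideways} almost everywhere. It satisfies \eqref{eq:A}--\eqref{eq:lipschitz} and $w(t,0) = z(t,0) = H(t)$. Because $|u|/r$ is bounded, the density and the velocity field are Lipschitz continuous across $\vec x = 0$. They solve the Euler equations on $(0,\infty) \times \mathbb R^d$.

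 \emph{Cut-off.} Let $L \geq 4c(\bar h)$. For $r \geq L$ one has $\tau = t + r/c(\bar h) \geq 1$ and $H(\tau) = \bar h$. In this region $w$ and $z$ differ from $\bar h$ by at most $K_1 \delta(\bar h)$, and their derivatives are $\mathcal O(1/r)$, uniformly in $t$. At $t = 1$, multiply $w - \bar h$ and $z - \bar h$ by a fixed cut-off function of $r/L$ with values in $[0,1]$, equal to 1 for $r \leq 3L$ and to 0 for $r \geq 4L$.

 On $r \geq L$ the new data have a Lipschitz constant $\mathcal O(1/L)$, and the source terms are $\mathcal O(1/L)$ as well. By the local theory in one spatial dimension (\cite{liyu85}), for large $L$ they have a Lipschitz solution for $0 \leq t \leq 1$ in their domain of determinacy. It stays within $K\delta(\bar h)$ of $\bar h$. Its characteristic speeds are below $2c(\bar h) \leq L/2$ in modulus. It is therefore defined for $r \geq 3L/2$, agrees with $(w,z)$ for $3L/2 \leq r \leq 5L/2$, and is the state of rest for $r \geq 5L$. Use it in place of $(w,z)$ for $r \geq 2L$.

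 Finally, replace $(t,u)$ by $(1-t,-u)$. Equation \eqref{eq:mainbound} follows from
 \[ |h - H| + |u| = \max(|w - H|, |z - H|) \qedhere \]
\end{proof}

\subsection{Examples}

\subsubsection{Polytropic gas}

For $p = \rho^\gamma/\gamma$ with $\gamma > 1$, take $h = 2c/(\gamma-1)$. By homogeneity one can choose $M$ proportional to $1/h$ and $\delta$ proportional to $h$. Thus there is a number $a_0(\gamma, d) > 0$ such that every smooth central density which is constant near $t=0$ and satisfies
\begin{align*}
 0 \leq (1-t) \frac{\dd}{\dd t} \ln \rho(t,0) \leq a_0
\end{align*}
is realized. This includes power laws with small exponents, as in \cite{jenssen20,jenssen25}. It also includes $\rho(t,0) \sim \ln\ln\frac{1}{1-t}$, and solutions for which $\ln \rho(t,0)/\ln(1-t)$ has no limit.

\subsubsection{Pressure laws without scaling}

For the covolume gas $p = (1/\rho - b)^{-\gamma}$ with $b > 0$ one has $\rmax = 1/b$, and \eqref{eq:gnl} holds. Corollary \ref{cor:implosion} yields solutions whose pressure becomes unbounded while the density stays bounded. The law $p = \rho^\gamma(1 + a \sin\ln\rho)$ satisfies \eqref{eq:gnl} for small $a$, and is not asymptotic to any power law. In the relativistic case, every law with $c < 1$ and $p'' \geq 0$ is covered.

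\subsubsection{Cases without implosion}

For $d = 1$ the right-hand sides of \eqref{eq:sideways} vanish, and $w$ and $z$ are bounded by their initial values.

Genuine nonlinearity cannot simply be omitted either. The stiff relativistic fluid $p = \rho$ has $c = 1$ and $g_0 = 0$. For radial flows, $\sqrt\rho \cosh u$ and $\sqrt\rho \sinh u$ then solve the linear equations \eqref{eq:acoustic}. For $d = 3$, Equation \eqref{eq:bk} shows that the density remains bounded on bounded time intervals for all bounded Lipschitz data.

\section{Bounded weak solutions} \label{sec:weak}

This Section concerns the Newtonian equations \eqref{eq:euler}, with $p$ continuous up to $\rho = 0$. The energy is
\begin{align*}
 \eta := \frac12 \rho |\vec v|^2 + \Pi(\rho) \qquad \text{with} \quad \Pi(\rho) := \rho \int_{\bar\rho}^\rho \frac{p(\sigma)}{\sigma^2} \dd\sigma
\end{align*}

\begin{definition}[Bounded admissible solution]
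 A weak solution of the Cauchy problem for \eqref{eq:euler} on $[0,T) \times \mathbb R^d$ is called \emph{bounded} if $\vec v \in L^\infty$, $\rho \geq 0$ and $\operatorname{ess\,sup} \rho < \rmax$. It is called \emph{admissible} if $\del_t \eta + \div((\eta + p)\vec v) \leq 0$ holds in the sense of distributions, including the initial data.
\end{definition}

No symmetry is assumed, and vacuum is allowed. For $\rmax = \infty$, boundedness has its usual meaning.

\begin{theorem}[Non-existence] \label{thm:nonexistence}
 Assume $d \geq 2$ and \eqref{eq:gnl}, and let $\eps > 0$. There are continuous data $q_0 = (\rho_0, \vec v_0)$ that are smooth away from one point and equal $\bar q := (\bar\rho, 0)$ outside the unit ball, with
 \begin{align*}
  \| q_0 - \bar q \|_{L^\infty} &\leq \eps & \mathrm{TV}(q_0) &\leq \eps
 \end{align*}
 such that there is no bounded admissible solution on $[0,T) \times \mathbb R^d$ for any $T > 0$.
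\end{theorem}
\begin{proof}
 One may assume that $\eps$ is small. Choose densities $\bar\rho < \rho_1 < \rho_2 < \ldots \to \rmax$. For each $j \geq 1$, Corollary \ref{cor:implosion} provides a Lipschitz solution $\hat q_j$ with $|\hat q_j(0, \cdot) - \bar q| \leq 2^{-j}\eps$, and a time $t_j < 1$ at which its central density exceeds $\rho_j$. By \eqref{eq:mainbound} its density stays in a compact subset of $(0,\rmax)$ for $t \leq t_j$.

 Any function $\rho \leq \rho_j$ has a fixed positive $L^2$ distance from this density near $(t_j, 0)$. By Lemma \ref{lem:energy} there are thus $S_j \geq 1$ and $\theta_j > 0$ with the following property: no admissible solution on $[0,t_j)$ with $\rho \leq \rho_j$ and $|\vec v| \leq j$ has data within $\theta_j$ of $\hat q_j(0,\cdot)$ on the ball $|\vec x| \leq S_j$. Let $q_j$ be a mollification of $\hat q_j(0,\cdot)$ within this tolerance. Enlarge $S_j$ such that the ball contains the support of $q_j - \bar q$.

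 Set $\vec x_j := (2^{-j}, 0, \ldots, 0)$ and
 \begin{align*}
  q_0(\vec x) := \bar q + \sum_{j \geq 1} (q_j - \bar q)\Big( \frac{\vec x - \vec x_j}{L_j} \Big)
 \end{align*}
 Here $L_j > 0$ is chosen so small that $L_j S_j \leq 2^{-j-2}$ and $L_j^{d-1} \mathrm{TV}(q_j) \leq 2^{-j}\eps$. The balls $|\vec x - \vec x_j| \leq L_j S_j$ are disjoint, and $q_0$ has the stated size and regularity.

 Suppose that a bounded admissible solution exists on $[0,T)$. For large $j$ it satisfies $\rho \leq \rho_j$ and $|\vec v| \leq j$, and $L_j t_j < T$. Translating it by $\vec x_j$ and rescaling it by $L_j$ gives a solution of the kind that has been excluded.
\end{proof}

\section{Conclusions and outlook}

Implosion in multiple spatial dimensions does not depend on a scaling symmetry of the pressure law. It occurs for all genuinely nonlinear barotropic fluids, at any sufficiently slow rate, and at arbitrarily small velocities. On each scale the flow stays close to a constant state, as does the logarithmic solution of linear acoustics. The nonlinearity is needed in order to make the initial data Lipschitz continuous.

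It also follows that smallness of the data in $L^\infty \cap BV$ does not ensure the existence of a bounded admissible solution. For the data of Theorem \ref{thm:nonexistence}, no numerical method can be both uniformly bounded and convergent almost everywhere to an admissible solution.

The method yields Lipschitz data only. Whether every genuinely nonlinear fluid implodes from $C^\infty$ data, and whether smooth data enforce a minimal blow-up rate, is not decided here.

\appendix

\section{Relative energy} \label{app:energy}

The following estimate is the local stability estimate of \cite{dafermos79}. The argument is recalled because vacuum is allowed in the weak solution.

\begin{lemma} \label{lem:energy}
 Let $\hat q = (\hat\rho, \hat{\vec v})$ be a bounded Lipschitz solution of \eqref{eq:euler} on $[0,T] \times \mathbb R^d$, with $\hat\rho$ in a compact subset of $(0,\rmax)$. Let $B_1 < \rmax$ and $B_2 < \infty$. Then there are $C$ and $S$ such that every admissible solution with data $q_0$, $0 \leq \rho \leq B_1$ and $|\vec v| \leq B_2$ satisfies
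 \begin{align*}
  \int_0^T \dd t \int_{|\vec x| \leq 1} \dd \vec x \, |\rho - \hat\rho|^2 \leq C \sup_{|\vec x| \leq S} |q_0(\vec x) - \hat q(0, \vec x)|^2
 \end{align*}
\end{lemma}
\begin{proof}
 For a function $f$ write $f(\rho|\hat\rho) := f(\rho) - f(\hat\rho) - f'(\hat\rho)(\rho - \hat\rho)$, and define
 \begin{align*}
  E &:= \tfrac12 \rho |\vec v - \hat{\vec v}|^2 + \Pi(\rho|\hat\rho) & \vec F &:= E \vec v + (p(\rho) - p(\hat\rho))(\vec v - \hat{\vec v})
 \end{align*}
 The energy inequality and the weak form of \eqref{eq:euler}, tested with Lipschitz functions, give the relative energy inequality
 \begin{align*}
  \del_t E + \div \vec F \leq -\rho (\vec v - \hat{\vec v}) \otimes (\vec v - \hat{\vec v}) : \nabla \hat{\vec v} - p(\rho|\hat\rho) \, \div \hat{\vec v}
 \end{align*}
 One has $|\rho - \hat\rho|^2 + |p(\rho|\hat\rho)| + |\vec F| \leq C' E$. For $\rho \geq \hat\rho/2$ this follows from Taylor's formula and $\Pi'' = p'/\rho > 0$. For $\rho < \hat\rho/2$ the left-hand side is bounded, and $E$ is bounded away from zero. Integrate over the cone $|\vec x| \leq 1 + C'(T-t)$ and apply Gronwall's lemma. As $E \leq C''|q_0 - \hat q(0,\cdot)|^2$ at $t = 0$, the assertion follows.
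\end{proof}

\section{Derivation of the estimates} \label{app:estimates}

This Section proves Theorem \ref{thm:estimates}, whose assumptions are in force throughout. The constants in $\Oe$ depend only on $d$. By Definition \ref{def:slow} and \eqref{eq:M2}, the local quantities vary slowly:
\begin{align}
 \left| \frac{\dd H}{\dd \ln\tau} \right| &\leq \delta &
 \left| \frac{\dd \ln c_0}{\dd \ln\tau} \right|, \ \left| \frac{\dd \ln\delta}{\dd \ln\tau} \right|, \ \left| \frac{\dd \ln\Lambda}{\dd \ln\tau} \right| &\leq \eps_0 \label{eq:vary}
\end{align}

\begin{lemma}[Initial radius] \label{lem:initial}
 At $r = r_0$ one has $|w - H| = |z - H| \leq 2\delta y$ and $0 \leq P = N \leq 3\delta/\tau$.
\end{lemma}
\begin{proof}
 Here $w = z = H(t)$. If $y \geq \frac12$, then $R(\tau) \leq 2r_0 \leq R(t_0)$, and so $t \leq \tau \leq t_0$. As the history is constant on $(0,t_0]$, all the quantities vanish. If $y \leq \frac12$, then $t \geq \tau/2$ and $\ln(\tau/t) = -\ln(1-y) \leq \frac32 y$. The claim follows from \eqref{eq:slow} and \eqref{eq:vary}.
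\end{proof}

In the next four Lemmas, a smooth solution of \eqref{eq:wall} on a strip $r_0 \leq r \leq r_1$ is considered. It is assumed to satisfy \eqref{eq:A} and the upper bound in \eqref{eq:B}. In particular
\begin{align}
 |u| \leq K_1 \delta y \label{eq:u}
\end{align}
and $(w,z) \in Q(H)$, as $K_1 \eps_0 \leq 1$. From \eqref{eq:M1} and $\delta M \leq \eps_0$ one obtains
\begin{align}
 c_0 \alpha_\pm &= 1 + \Oe & k_\pm &= 1 + \Oe & |u| \, |\nabla k_\pm| &= \Oe \label{eq:coefficients}
\end{align}
By finite speed of propagation the solution equals $\bar h$ for large $t$. All arguments therefore take place on a compact set.

Differentiating \eqref{eq:tau} gives $\dd\tau = (1 + \Oe)(\dd t + \dd r/c_0)$. Together with $y = 1 - t/\tau$ this yields
\begin{align}
 R D_+ \ln\tau &= 2 + \Oe & R D_+ y &= 1 - 2y + \Oe \label{eq:Dplus}\\
 R D_- \ln\tau &= \Oe & R D_- y &= 1 + \Oe \label{eq:Dminus}
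\end{align}
On the boundary $t = 0$ one has $y = 1$ and $R\, \del_r \ln\tau = 1 + \Oe$.

\begin{lemma}[Amplitude] \label{lem:amplitude}
 The inequalities \eqref{eq:A} are strict.
\end{lemma}
\begin{proof}
 Write $\beta := b_+ - b_- = 100\, y\, \ee^{-2y}$. For $0 < y \leq 1$ one computes
 \begin{align}
  b_-' - \frac{n\beta}{2y} &= 3 \label{eq:barrier1}\\
  (1-2y) b_+' + \frac{n\beta}{2y} &= 3(1-2y) + 100\, \ee^{-2y} \big[ (1-2y)^2 + n(1-y) \big] \geq \frac52 \label{eq:barrier2}
 \end{align}
 because the bracket is at least $7/16$. Also $n\beta(1)/2 > 6$.

 Fix a sign $\sigma = \pm 1$, and set
 \begin{align*}
  \varphi &:= \sigma(w - H) - \delta b_+ & \psi &:= \sigma(z - H) - \delta b_-
 \end{align*}
 Both functions are nonpositive on the strip, and negative at $r = r_0$ by Lemma \ref{lem:initial}. Suppose that one of them vanishes at a point with $r > r_0$. Its $r$-derivative is nonnegative there. Its $t$-derivative vanishes if $t > 0$, and is nonpositive if $t = 0$.

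 If $\psi = 0$, this implies $D_- \psi \geq 0$. On the other hand, $\varphi \leq \psi$ means $\sigma(w - z) \leq \delta\beta$. Equations \eqref{eq:sideways}, \eqref{eq:vary}, \eqref{eq:coefficients} and \eqref{eq:Dminus} then give
 \begin{align*}
  R D_- \psi \leq \delta \Big( \frac{n\beta}{2y} - b_-' + \Oe \Big) < 0
 \end{align*}
 by \eqref{eq:barrier1}. This is a contradiction.

 If $\varphi = 0$, then $\sigma(w - z) \geq \delta\beta$. For $t > 0$ one has $D_+ \varphi \geq 0$, whereas \eqref{eq:Dplus} and \eqref{eq:barrier2} give
 \begin{align*}
  R D_+ \varphi \leq \delta \Big( -\frac{n\beta}{2y} + 2 - (1-2y) b_+' + \Oe \Big) < 0
 \end{align*}
 For $t = 0$ the boundary condition implies $\del_r w = D_+ w$, and thus
 \begin{align*}
  R\, \del_r \varphi \leq \delta \Big( -\frac{n\beta(1)}{2} + 1 + \Oe \Big) < 0
 \end{align*}
 Both cases are impossible.
\end{proof}

\begin{lemma}[Signs] \label{lem:signs}
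 One has $P \geq 0$, $N \geq 0$, and
 \begin{align}
  D_+ P &\leq -g P^2 + \frac{n}{r} \Big( N - \frac{P}{4} \Big) \label{eq:Pineq}\\
  D_- N &\leq \frac{n}{r} P - \frac{1}{4r} N \label{eq:Nineq}
 \end{align}
\end{lemma}
\begin{proof}
 By \eqref{eq:coefficients}, $\del_w(k_\pm u) = \frac12 + \Oe$ and $\del_z(k_\pm u) = -\frac12 + \Oe$. Differentiating \eqref{eq:sideways} with respect to $t$ therefore gives
 \begin{align*}
  D_+ P &= (-gP + N \del_z \alpha_+) P + \frac{n}{2r} \big[ (1 + \Oe) N - (1 + \Oe) P \big]\\
  D_- N &= -(P \del_w \alpha_- + N \del_z \alpha_-) N + \frac{n}{2r} \big[ (1 + \Oe) P - (1 + \Oe) N \big]
 \end{align*}
 Regard the first parenthesis in each equation as a given bounded coefficient. Then this is a linear transport system whose off-diagonal coefficients are positive. Its data at $r = r_0$ are nonnegative, and $P = 0$ on the inflow boundary $t = 0$. Picard iteration along the characteristics shows that $P, N \geq 0$.

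 By \eqref{eq:M1} and the assumed bound on $N$,
 \begin{align*}
  N |\nabla \alpha_\pm| \leq \frac{K_2 \delta M}{\tau c_0} \leq \frac{K_2 \eps_0}{R} \leq \frac{K_2 \eps_0}{r}
 \end{align*}
 All the quadratic terms except $-gP^2$ can thus be absorbed into the terms $\Oe$. This yields \eqref{eq:Pineq}--\eqref{eq:Nineq}.
\end{proof}

\begin{lemma}[Incoming wave] \label{lem:incoming}
 One has $N \leq K_2 \delta/(2\tau)$.
\end{lemma}
\begin{proof}
 Fix a point of the strip with radius $r_*$, and denote the local quantities there by $\tau_*$, $c_*$, $\delta_*$, $R_*$. Follow the characteristic of $D_-$ from this point to $r = r_0$. Along this way $t$ increases, so the boundary $t = 0$ is not met again. By \eqref{eq:Dminus}, $\dd\ln\tau/\dd y = \Oe$ on the characteristic. Thus $\tau$, $c_0$, $\delta$ and $R$ agree with their starred values up to factors $1 + \Oe$. In particular \eqref{eq:u} gives
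 \begin{align*}
  |u| \leq m r \qquad \text{with} \quad m := \frac{2K_1 \delta_*}{R_*}
 \end{align*}

 The quantity $P$ in \eqref{eq:Nineq} is essentially a derivative along the characteristic. Indeed, $D_- w = D_+ w + (\alpha_+ + \alpha_-) P$, and \eqref{eq:sideways} implies
 \begin{align*}
  (\alpha_+ + \alpha_-) P = 2 D_- u + \frac{n}{r} (k_+ + k_-) u
 \end{align*}
 As $P \geq 0$ and $\alpha_+ + \alpha_- \geq 1/c_*$, it follows that $P \leq c_* (2 D_- u + 3nm)$. Inserting this into \eqref{eq:Nineq} gives
 \begin{align*}
  D_- \big( r^{1/4} N \big) \leq n c_* r^{-3/4} (2 D_- u + 3nm)
 \end{align*}
 Since $u = 0$ at $r = r_0$, integration by parts along the characteristic yields
 \begin{align*}
  \int_{r_0}^{r_*} \dd r \, r^{-3/4} D_- u = r_*^{-3/4} u + \frac34 \int_{r_0}^{r_*} \dd r \, r^{-7/4} u \leq 4 m r_*^{1/4}
 \end{align*}
 At $r = r_0$ one has $N \leq 4\delta_*/\tau_*$ by Lemma \ref{lem:initial}. With $c_* m = 2K_1 \delta_*/\tau_*$ one obtains, at the chosen point,
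 \[ N \leq \frac{4\delta_*}{\tau_*} + n c_* m (8 + 12n) = \frac{K_2 \delta_*}{2\tau_*} \qedhere \]
\end{proof}

\begin{lemma}[Outgoing wave] \label{lem:outgoing}
 One has $P < \bar P := \Lambda/\tau$.
\end{lemma}
\begin{proof}
 By \eqref{eq:M1}, $c_0 g_0(H) \leq M$, and so $\Lambda \geq 8/M \geq 8\delta/\eps_0$. For small $\eps_0$ this gives $N \leq \bar P/4$ on the strip, and $P < \bar P$ at $r = r_0$. On the boundary $t = 0$ one has $P = 0$.

 Suppose that $P = \bar P$ somewhere, and consider such a point with the smallest radius. There $t > 0$ and $D_+ P \geq D_+ \bar P$. By \eqref{eq:vary} and \eqref{eq:Dplus}, $R D_+ \bar P \geq -3\bar P$. But \eqref{eq:Pineq} and $g \geq g_0(H)/2$ give
 \begin{align*}
  R D_+ P \leq -R g \bar P^2 \leq -\tfrac12 c_0\, g_0(H) \Lambda \bar P = -4\bar P
 \end{align*}
 which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimates}]
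 With $r$ as the evolution variable, \eqref{eq:wall} is a mixed problem for a strictly hyperbolic diagonal system in one spatial dimension. The boundary $t = 0$ is non-characteristic. The data are constant near the corner, so all compatibility conditions hold. The boundary condition is equivalent to the ordinary differential equation
 \begin{align*}
  \del_r w = -\frac{n k_+}{2r}(w - z) \qquad \text{at } t = 0
 \end{align*}
 It determines the entering variable $w$ from the leaving variable $z$, with a gain of one derivative. The usual iteration along characteristics therefore applies (\cite{liyu85}). It gives a smooth solution on a short interval of $r$. The solution can be continued as long as its values stay in a compact subset of the domain of the coefficients and its first derivatives stay bounded.

 By Lemma \ref{lem:initial}, \eqref{eq:A} and the upper bound in \eqref{eq:B} hold strictly at $r = r_0$. By Lemmas \ref{lem:amplitude} and \ref{lem:incoming} they hold strictly on every closed strip on which they hold at all. As the solution is constant for large $t$, they persist as long as it exists. Lemmas \ref{lem:signs} and \ref{lem:outgoing} then give the remaining bounds in \eqref{eq:B}--\eqref{eq:C}. Finally, $\tau$ is bounded away from zero for $r \geq r_0$. The estimates and \eqref{eq:sideways} thus verify the continuation criterion on every strip, and the solution exists for all $r \geq r_0$.
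\end{proof}

\end{document}
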